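\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\WW}{{\mathbb W}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\bB}{{\mathbb B}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\fU}{{\mathfrak U}}
\newcommand{\wR}{{\widetilde R}}
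\newcommand{\Kbar}{{\overline K}}
\newcommand{\Kur}{K_0^{\rm ur}}
\newcommand{\et}{{\rm et}}
\newcommand{\dR}{{\rm dR}}
\newcommand{\HK}{{\rm HK}}
\newcommand{\st}{{\rm st}}
\newcommand{\pst}{{\rm pst}}
\newcommand{\gp}{{\rm gp}}
\newcommand{\OB}{\cO\bB_{\rm dR,log}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{The semistable comparison isomorphism\\ without semistable reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Fix a complete discretely valued field $K$ of characteristic $0$ with perfect residue field $k$ of characteristic $p$, and a uniformizer $\pi$. Let $\fX$ be a proper flat formal scheme over $\cO_K$ with smooth generic fibre $X$. Give $\fX$ a fine and saturated log structure which is \emph{log regular} and contains $\pi$. The basic example is a regular model with a normal crossings divisor containing the special fibre. The components of the special fibre may have any multiplicities, including multiples of $p$, so $\fX$ need not be log smooth over $\cO_K$. Every smooth projective curve has such a model over the given field $K$, and resolution of singularities predicts the same in all dimensions.

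Let $\bL$ be a $\Z_p$-local system on the Kummer \'etale site of $X$ and put
$$V^i:=H^i\bigl(X_C^{\rm ket},\bL\bigr)[1/p],\qquad C:=\widehat{\Kbar}.$$
Suppose that $\bL$ is semistable, that is, associated with a log $F$-isocrystal $\cE$ on the special fibre $\fX_k$. The main theorem of Andreatta and Iovita \cite[Thm.~1.1]{AI} makes two assertions: $V^i$ is a semistable representation, and $D_\st(V^i)$ is the log crystalline cohomology of $\cE$. It assumes that $\fX$ is algebraic, has local equations $x_1\cdots x_a=\pi^\alpha$, and deforms globally to $W(k)[\![Z]\!]$. For our $\fX$ the first assertion is false. We show that the second one survives, in four steps.

\medskip\noindent
1) We define the Hyodo--Kato cohomology $H^i_\HK(\fX_k,\cE)$ as the absolute log convergent cohomology of $\cE$ with a logarithm of $\pi$ adjoined. It depends only on $\cE$ and on the reduced special fibre, with its log structure and the section $\pi$.

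\medskip\noindent
2) The same construction, applied to local semistable models, gives a complex of sheaves $\cH$ on $X_\et$. It does not refer to a global model.

\medskip\noindent
3) We prove a \emph{purity theorem}: $H^i_\HK(\fX_k,\cE)=H^i(X_\et,\cH)$ for every log regular model, proper or not. See Theorem \ref{thm:purity}.

\medskip\noindent
4) We compare the cohomology of $\cH$ with that of $\bL$. The result is the following, where $E$ denotes the log connection on $X$ defined by $\cE$.

\begin{theorem}\label{thm:A}
Let $\fX$ be a proper log regular model as above, and let $\bL$ be associated with $\cE$.

a) For every $i\ge0$ there is a natural isomorphism of $(\varphi,N)$-modules
$$D_\st(V^i)\cong H^i_\HK(\fX_k,\cE).$$
The natural map $H^i_\HK(\fX_k,\cE)\otimes_{K_0}K\to H^i_\dR(X,E)$ is injective, and the filtration of $D_\st(V^i)\otimes_{K_0}K$ is the one induced by the Hodge filtration.

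b) The representation $V^i$ is semistable if and only if this map is bijective. This is the case if $\fX$ is log smooth over $\cO_K$ with reduced special fibre, and then $H^i_\HK(\fX_k,\cE)$ is the usual log crystalline cohomology of $\cE$.
\end{theorem}

Parts a) and b) together contain the theorem of \cite{AI}, with no deformation and no algebraicity. Part a) is close to optimal. The special fibre also determines the whole tame part of $D_\pst(V^i)$. It does not determine the wild part, and for arbitrary normal models it does not even determine $\dim D_\st(V^i)$. See Corollary \ref{cor:tame} and Remark \ref{rmk:sharp}.

The wild part is recovered by $\cH$, and for this no model is needed. Call $\bL$ \emph{locally semistable} if it is semistable on the members of an \'etale covering of $X$ by affinoids with semistable models.

\begin{theorem}\label{thm:B}
Let $X$ be any proper smooth rigid space over $K$ with a normal crossings divisor, possibly empty. Let $\bL$ be locally semistable. Then $\cH$ is canonically attached to $\bL$, and
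$$D_\pst(V^i)\cong \colim_{L/K\ {\rm finite}}H^i(X_{L,\et},\cH),\qquad D_\st(V^i)\cong H^i(X_\et,\cH),$$
compatibly with $\varphi$, $N$, the Galois action and, after extending scalars, the filtrations.
\end{theorem}

When the divisor is empty, the recent preprint of Du \cite[Thm.~1.4]{Du}, together with \cite{Ha} and \cite[Thm.~1.1]{GY}, shows that every de Rham $\Z_p$-local system is locally semistable. Granting this, Theorem \ref{thm:B} applies to all de Rham $\Z_p$-local systems on all proper smooth rigid spaces. Our proofs do not use \cite{Du} or \cite{GY}. We do not remove the hypothesis of local semistability along a boundary, and we do not treat $\Q_p$-local systems without a lattice.

\medskip
The semistable comparison with coefficients goes back to Faltings \cite{Fa} and to \cite{AI}. For proper semistable formal schemes it was proved by Du, Moon and Shimizu, using work of Tian \cite{Ti}, and again by Diao, Duan and Yao \cite{DDY}. See the introduction of \cite{DDY}, which also reports an announcement of a more general version by Inoue and Koshikawa. We therefore claim no novelty for log smooth models with reduced special fibre. We know of no earlier statement of Theorem \ref{thm:A}a) for models which are not log smooth. Its $l$-adic prototype is the description of tame nearby cycles by log purity; see \cite{Il}. For constant coefficients, Theorem \ref{thm:B} is a form of the comparison theorem of Colmez and Nizio{\l} \cite{CN}, see also \cite{Bo}, and a motivic theory of $p$-adic nearby cycles is developed in \cite{BGV}.

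In chapter 2 we set up the global theory and deduce both theorems from local results. The sheaf $\cH$ follows the method of Beilinson \cite{Bei}, as used in \cite{NN} and \cite{CN}. The adjunction of a logarithm comes from Kim--Hain \cite{KH} and Ertl--Yamada \cite{EY}; Yamada \cite{Ya} treated unipotent coefficients. As in \cite{GY}, the de Rham comparison is used as an input. Chapter 3 contains the local theory, which has two parts.

\smallskip
a) We compute the de Rham cohomology of the tube of the special fibre and of its annular parts. This uses Dwork's trick and a decomposition along strata in the manner of Gro{\ss}e-Kl\"onne \cite{GK}.

\smallskip
b) We prove purity, which is the main point. A small log regular ring has a perfectoid cover, as in \cite{GR}. The relative Fargues--Fontaine annulus of that cover is a limit of annular parts of tubes. \'Etale coverings of $X$ therefore induce \'etale coverings of these annular parts, and this gives a retraction from the cohomology of $\cH$ onto that of the special fibre. A trace argument shows that the retraction is injective. The idea of proving purity by tilting is due to \v Cesnavi\v cius and Scholze \cite{CS}. The view of Hyodo--Kato cohomology as de Rham cohomology of the Fargues--Fontaine curve is developed in \cite{ABLRS}.

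\section{Hyodo--Kato cohomology and period sheaves}

\subsection{Notations}

Put $\WW=W(k)$ and $K_0=\WW[1/p]$, with Frobenius $\sigma$. The letter $L$ denotes a finite extension of $K$, and $L_0$ is its maximal unramified subfield. Let $\Kur\subset\Kbar$ be the union of the fields $L_0$. For a Banach ring $A$ we write $A^\circ$ for the power-bounded elements, $A^{\circ\circ}$ for the topologically nilpotent ones, and $\overline A=A^\circ/A^{\circ\circ}$. Monoids are written multiplicatively.

Complexes are placed in degrees $\ge0$ and regarded in the derived $\infty$-category. A \emph{basis} of a site is a full subcategory by whose objects every object can be covered. Sheaves, and maps between them, may be defined on a basis.

\subsubsection{The period rings}\label{sec:rings}

Let $(\Lambda,\Lambda^+)$ be a perfectoid pair of characteristic $p$ with pseudo-uniformizer $\varpi$. For $I=[a,b]$ with $a\le b$ in $p^\Z$, put
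$$A_I(\Lambda)=W(\Lambda^+)\langle x_1,x_2\rangle/\bigl([\varpi]^ax_1-p,\ x_1x_2-[\varpi]^{b-a}\bigr),\qquad B_I(\Lambda)=A_I(\Lambda)[1/p].$$
Then $B_I(\Lambda)$ is the ring of functions on $|[\varpi]|^b\le|p|\le|[\varpi]|^a$, and it is uniform \cite[\S5.3]{KL}. Frobenius identifies $B_I$ with $B_{pI}$. The ring $A_I(\Lambda)$ is $[\varpi]$-adically complete and has no $[\varpi]$-torsion. Modulo $[\varpi]^a$ it is free over $\Lambda^+/\varpi^a$ on the powers of $x_1$ and of $x_2$.

For $\Lambda=C^\flat$ and $\varpi=p^\flat$ we write $B_I$, and we put $B=\lim_IB_I$. Let $t=\log[\varepsilon]$ and $\ell=\log[\pi^\flat]$, with $\varphi(\ell)=p\ell$ and $N=-d/d\ell$. If $1\in I$ we map $B_I[\ell]$ to $B_\dR^+$ by $\ell\mapsto\log([\pi^\flat]/\pi)$. For every $p$-adic representation $V$ of $G_L$ one has
\begin{equation}\label{eq:berger}
\bigl(V\otimes B[1/t][\ell]\bigr)^{G_L}=D_{\st,L}(V).
\end{equation}
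Indeed $B[\ell]$ lies between Berger's rings $\widetilde B^+_{\log}$ and $\widetilde B^\dagger_{\log}$, and by \cite[Prop.~3.4]{Ber} these two rings give the same invariants on every twist of $V$.

\subsubsection{Assumptions}\label{sec:assumptions}

From now on $X$ is a quasi-compact separated smooth rigid space over $K$. It carries the log structure $M$ of a normal crossings divisor, called the boundary. Differential forms are always logarithmic.

A \emph{log regular model} of $X$ is a separated flat formal $\cO_K$-scheme $\fX$ of finite type, with a fine and saturated log structure $M$, satisfying three conditions. Its generic fibre is the log adic space $X$. The element $\pi$ is a section of $M$. \'Etale locally $\fX=\Spf R$, with a chart making $\Spec R$ log regular in the sense of \cite{K2}.

\begin{definition}
A \emph{frame} of $\fU=\Spf R$ consists of a fine and saturated monoid $P$ with $P^\gp$ free, a non-invertible $f\in P$, the $p$-adic completion $\wR$ of an \'etale $\WW[P]$-algebra, a unit $u\in\wR$, and a $\WW$-isomorphism
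$$R\cong\wR/(p-uf)$$
for which $P\to R$ is a chart. We call $\fU$ \emph{small} if it has a frame such that, for every face $G\subset P$ not containing $f$, the closed subscheme of $\Spec R$ defined by $P\setminus G$ is irreducible.
\end{definition}

An affine formal scheme \'etale over a framed one is framed, by lifting the \'etale algebra.

Let $\pi_L$ be a uniformizer of $L$. Let $P$ be the monoid of monomials in $y_1,\dots,y_a$, $z_1,\dots,z_b$, $s_1^{\pm1},\dots,s_c^{\pm1}$, and put $Z=y_1\cdots y_a$. If $R$ is \'etale over $\cO_L\langle P\rangle/(Z-\pi_L)$, the minimal polynomial of $\pi_L$ over $L_0$ provides a frame in which $f$ is a power of $Z$. We call $\Spf R$ \emph{semistable} if it is small for this frame and $L$ is algebraically closed in $R[1/p]$.

An affinoid $U\in X_\et$ is called small, or semistable, if it has a log regular model $\fU$ with that property. By Lemma \ref{lem:small}, the model $\fU$ is functorial in $U$. By the same lemma, the small affines form a basis of $\fX_\et$ and the semistable affinoids form a basis of $X_\et$.

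\subsection{Isocrystals and their cohomology}

We shall evaluate isocrystals on tubes, on rigid spaces and on period rings. The following category contains all three.

\subsubsection{Test objects}

\begin{definition}
A \emph{test object} $T$ consists of:

(i) a bounded commutative differential graded $K_0$-algebra $\Omega_T^\bullet$ in degrees $\ge0$, whose terms are Banach spaces and whose product and differential are continuous; we put $A_T=\Omega^0_T$;

(ii) an integral quasi-coherent log structure $M_T$ on $\Spec A_T^\circ$;

(iii) an extension of $d$ to a log derivation $(d,\dlog)$ with values in $\Omega_T^1$ such that $d\circ\dlog=0$.

A morphism $T'\to T$ is a continuous map $\Omega_T^\bullet\to\Omega_{T'}^\bullet$ of differential graded algebras, together with a map of log structures respecting $\dlog$. The \emph{reduction} $\overline T$ is the $k$-scheme $\Spec\overline{A_T}$ with the inverse image log structure.
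\end{definition}

We tacitly bound the cardinality of test objects. It is enough to give (ii) and (iii) on a chart. For example, a small affinoid $U$ with its de Rham algebra is a test object, and its reduction is the reduced special fibre of $\fU$.

\begin{lemma}\label{lem:hensel}
The map $\Gamma(M_T)\to\Gamma(M_{\overline T})$ is surjective, and its fibres are torsors under $1+A_T^{\circ\circ}$.
\end{lemma}

\begin{proof}
The ring $A_T^\circ$ is a filtered union of $p$-adically complete rings, and $A_T^{\circ\circ}$ is the radical of $p$. So $(A_T^\circ,A_T^{\circ\circ})$ is a henselian pair. Hence the sheaf $M_T/\cO^\times$ has the same sections as its restriction to $\overline T$ \cite[Tag 09ZH]{St}. The inverse image in $M_T$ of such a section is a ${\mathbb G}_m$-torsor. A trivialization of this torsor over $\overline T$ lifts, uniquely up to $1+A_T^{\circ\circ}$.
\end{proof}

\subsubsection{$F$-isocrystals}

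For a log regular model $\fX$, let $\fX^\natural(T)$ be the set of $k$-morphisms of log schemes $x\colon\overline T\to\fX_k$ which factor through a framed affine \'etale over $\fX$.

An \emph{isocrystal} $\cF$ on $\fX$ assigns to each pair $(T,x)$ a finite projective $A_T$-module $\cF(T)$ with an integrable connection $\cF(T)\to\cF(T)\otimes\Omega^1_T$, compatibly with base change. Let $T^\sigma$ be $T$ with its $K_0$-structure twisted by $\sigma$, and put $F^*\cF(T,x)=\cF(T^\sigma,{\rm Frob}\circ x)$. An \emph{$F$-isocrystal} is an isocrystal with an isomorphism $F^*\cF\cong\cF$. For framed $\fU$ set
$$\DR(\cF)(T)=\cF(T)\otimes_{A_T}\Omega^\bullet_T,\qquad R\Gamma(\fU^\natural,\cF)=R\lim_{(T,x)}\DR(\cF)(T).$$
This complex is functorial in $\fU$ and carries a Frobenius. Every morphism $T\to\fU^\natural$ gives an evaluation map from it to $\DR(\cF)(T)$.

\begin{remark}\label{rmk:shiho}
By Proposition \ref{prop:tube}, the tube $\cT$ of a frame is a torsor over $\fU^\natural$ under an open polydisc. So an isocrystal on $\fU$ is a vector bundle with integrable log connection on $\cT$ whose Taylor series converges on that polydisc, and $R\Gamma(\fU^\natural,\cF)$ is its de Rham cohomology. These are the locally free log convergent isocrystals of Shiho \cite{Sh}, and their cohomology. The same holds globally, since two factorizations of $x$ through $\fU_1$ and $\fU_2$ give one through $\fU_1\times_\fX\fU_2$.

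A locally free crystalline $F$-isocrystal on $\fX$ modulo $p$ gives an $F$-isocrystal in our sense by the usual argument of Dwork. Its value on the divided power envelope is a connection on a tube of small radius, whose Taylor series has positive radius of convergence. Pulling back by powers of Frobenius enlarges both radii to $1$.
\end{remark}

\subsubsection{The Hyodo--Kato cohomology of the special fibre}

Given $(T,x)$, the section $x^*\pi$ has lifts $\tilde\pi\in\Gamma(M_T)$ by Lemma \ref{lem:hensel}. Let $\cL(T)$ be the $A_T$-algebra generated by symbols $\ell_{\tilde\pi}$, subject to
$$\ell_{v\tilde\pi}=\ell_{\tilde\pi}+\log v\qquad(v\in1+A_T^{\circ\circ}).$$
It is a polynomial ring in any one of them. Put $\nabla\ell_{\tilde\pi}=\dlog\tilde\pi$ and $N=-d/d\ell_{\tilde\pi}$. Let Frobenius send the generator of $F^*\cL$ attached to $\tilde\pi^p$ to $p\ell_{\tilde\pi}$. The polynomials of degree $\le m$ form an $F$-isocrystal $\cL_m$. Cohomology with coefficients in $\cE\otimes\cL$ always means the colimit over $m$ of the cohomology of $\cE\otimes\cL_m$.

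\begin{definition}
For an $F$-isocrystal $\cE$ on $\fX$, let $H^i_\HK(\fX_k,\cE)$ be the cohomology of the sheaf on $\fX_\et$ associated with $\fU\mapsto R\Gamma(\fU^\natural,\cE\otimes\cL)$.
\end{definition}

It is a $K_0$-vector space with operators satisfying $N\varphi=p\varphi N$. Since every $\overline T$ is reduced, it depends only on the reduced log special fibre, the section $\pi$ and $\cE$.

\subsubsection{The Hyodo--Kato sheaf of the generic fibre}

An \emph{$F$-isocrystal on $X_\et$} is a system of $F$-isocrystals on the models $\fU$, compatible with pullback, where $U$ runs through the semistable affinoids in some covering sieve of $X$. An $F$-isocrystal on a log regular model $\fX$ defines one. In that case we enlarge the basis to all small $U$ that map to the generic fibre of a small affine of $\fX_\et$. This does not change the sheaves below.

Let $\cE$ be an $F$-isocrystal on $X_\et$. Define $\cH$ to be the sheaf on $X_\et$ associated with
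$$U\longmapsto R\Gamma(\fU^\natural,\cE\otimes\cL).$$
The modules $\cE(U)$ form a vector bundle $E$ with log connection on $X$. On the test object $U$ the element $\pi$ is a lift of itself, and $\dlog\pi=0$. Evaluating at $U$ and sending $\ell_\pi$ to $0$ gives a map
$$\iota\colon\cH\lra\DR(E).$$
Write $H^i(X_\Kbar,\cH)=\colim_LH^i(X_{L,\et},\cH)$.

\begin{proposition}\label{prop:HK}
The map $\iota$ induces an isomorphism
$$H^i(X_\Kbar,\cH)\otimes_{\Kur}\Kbar\cong H^i_\dR(X,E)\otimes_K\Kbar .$$
Moreover $H^i(X_\et,\cH)=H^i(X_\Kbar,\cH)^{G_K}$. In particular $\iota$ is injective on $H^i(X_\et,\cH)$.
\end{proposition}

\begin{proof}
Let $\fU$ be semistable over $\cO_L$. By Hensel's lemma every test object over $\fU^\natural$ is canonically an $L_0$-algebra. So $\cH$ is a module over the \'etale sheaf on $X$ defined by the Galois module $\Kur$. By Propositions \ref{prop:tube} and \ref{prop:annulus}(3), the map $R\Gamma(\fU^\natural,\cE\otimes\cL)\otimes_{L_0}L\to R\Gamma_\dR(U,E)$ is an isomorphism. Hence $\cH\otimes_{\Kur}\Kbar\cong\DR(E)$ as sheaves.

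Over $X_\Kbar$ the sheaves $\Kur$ and $\Kbar$ are constant. Cohomology commutes with direct sums because $X$ is quasi-compact and separated. This gives the first claim. The second is Galois descent for a sheaf of $\Q$-vector spaces.
\end{proof}

The next theorem is proved in \S\ref{sec:purityproof}.

\begin{theorem}[Purity]\label{thm:purity}
Let $\fX$ be a log regular model of $X$ and $\cE$ an $F$-isocrystal on $\fX$. Then the natural map $H^i_\HK(\fX_k,\cE)\to H^i(X_\et,\cH)$ is an isomorphism for every $i$.
\end{theorem}

\subsection{Semistable sheaves and their cohomology}

We use the pro-Kummer \'etale site of \cite{DLLZ1} and the period sheaves of \cite[\S2]{DLLZ2}. As there, we identify cohomology over the pro-object $X_\Kbar$ with cohomology over $X_C$.

\subsubsection{The sheaves $\bB_I(\cE)$}

Call an object $S$ of this site \emph{large} if it is log affinoid perfectoid, admits a map to $X_\Kbar$, and splits all its finite Kummer \'etale covers. Large objects form a basis: start from a log affinoid perfectoid object \cite[Prop.~5.3.12]{DLLZ1} and pass to a transfinite tower of finite covers.

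For large $S$ put $\bB_I(S)=B_I(\widehat\cO^\flat(S))$, with $\varpi=p^\flat$. Let $M^+(S)$ be the monoid of sections of $M$ whose image lies in $\cO^+(S)$. It is $p$-divisible. Let $M^{\flat+}(S)$ be its limit under $p$-th powers.

Define a test object $T_I(S)$ with ring $\bB_I(S)$ and no forms of positive degree. Its log structure is given by $M^{\flat+}(S)$ and the Teichm\"uller map. If $S$ lies over a small $U$, there is a natural morphism $T_I(S)\to\fU^\natural$. On rings it is
$$\cO^+(U)\lra\overline{\widehat\cO(S)}=\overline{\widehat\cO^\flat(S)}\xrightarrow{\ [\,\cdot\,]\ }\overline{\bB_I(S)}.$$
On monoids it sends $m\in M^+(U)$ to the class of any lift $m^\flat\in M^{\flat+}(S)$. Two lifts differ by a power of $\varepsilon$, and $[\varepsilon]-1$ is topologically nilpotent, so this is well defined.

The modules $\cE(T_I(S))$ form a locally free $\bB_I$-module over each $U$. These glue to a sheaf $\bB_I(\cE)$ on the pro-Kummer \'etale site of $X$. Frobenius is an isomorphism $T_{pI}(S)^\sigma\cong T_I(S)$ which lifts the Frobenius of $\fU_k$. It therefore identifies $\bB_I(\cE)$ with $\bB_{pI}(\cE)$. All this is compatible with pullback along morphisms of models.

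\begin{definition}\label{def:assoc}
A $\Z_p$-local system $\bL$ on $X^{\rm ket}$ is \emph{associated} with $\cE$ if we are given isomorphisms
$$c_I\colon\bB_I(\cE)[1/t]\cong\bL\otimes\bB_I[1/t],$$
compatible with restriction and Frobenius, such that $c_I$ and $c_I^{-1}$ have poles of order at most some $h$ independent of $I$. It is \emph{semistable on $\fX$} if it is associated with an $F$-isocrystal on $\fX$. It is \emph{locally semistable} if $X$ is covered by semistable affinoids $U$ such that $\bL|_U$ is semistable on $\fU$.
\end{definition}

This includes the sheaves called semistable in \cite{Fa}, \cite{AI} and \cite{GY}. Those come with a crystalline $F$-isocrystal and a Frobenius-equivariant isomorphism over $\bB_{\rm cris}$; in \cite{AI} it is obtained by taking horizontal sections. Since ${\mathbb A}_{\rm cris}$ maps to $\bB_{[a,b]}$ for $b\le1$, we get $c_I$ for these intervals. Frobenius gives the others.

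\subsubsection{The de Rham realization}\label{sec:dR}

Let $S$ be large over a small $U$, and let $1\in I$. For $n\ge1$ define a test object $T_{\dR,n}(S)$ by
$$\Omega^j=\bigl(\OB^+(S)/{\rm Fil}^{n-j}\bigr)\otimes_{\cO(U)}\Omega^j_U,$$
with the log structure given by $M^+(S)$. These are Banach spaces by the local description of $\OB^+$ in \cite[\S2.3]{DLLZ2}. This test object maps to $U$.

It also maps to $T_I(S)$. On rings we use $\bB_I\to\bB_\dR^+$. On monoids we send $m^\flat$, with first component $m$, to $m\cdot([m^\flat]/m)$. Here $[m^\flat]/m\in1+{\rm Fil}^1$ is the unit which $\OB^+$ contains by construction, and its logarithmic derivative is $-\dlog m$. The two resulting maps $T_{\dR,n}(S)\to\fU^\natural$ are equal.

Evaluating $\cE$ and passing to the limit over $n$ gives a horizontal isomorphism
\begin{equation}\label{eq:dR}
E\otimes\OB^+\cong\bB_I(\cE)\otimes_{\bB_I}\OB^+ .
\end{equation}
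Suppose that $\bL$ is associated with $\cE$. Then $E\otimes\OB\cong\bL\otimes\OB$. Thus $E=D_{\dR,\log}(\bL)$, which defines the Hodge filtration of $E$, and $\bL$ is de Rham away from the boundary. If $X$ is proper, \cite[Thm.~3.2.7 and \S3.6]{DLLZ2} says that the maps
$$\DR(E)\lra\bL\otimes\OB\otimes\Omega_X^\bullet\xleftarrow{\ \sim\ }\bL\otimes\bB_\dR$$
induce a filtered isomorphism
\begin{equation}\label{eq:CdR}
H^i_\dR(X,E)\cong D_\dR(V^i),
\end{equation}
and that $V^i$ is a de Rham representation.

\subsubsection{The period map}

\begin{proposition}\label{prop:period}
Let $X$ be proper and let $\bL$ be associated with an $F$-isocrystal $\cE$ on $X_\et$. There is a natural $\Kur$-linear map
$$\alpha\colon H^i(X_\Kbar,\cH)\lra V^i\otimes B[1/t][\ell]$$
commuting with $G_K$, $\varphi$ and $N$. Its composite with the map to $V^i\otimes B_\dR$ is $\iota$ followed by \eqref{eq:CdR}.
\end{proposition}

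\begin{proof}
We first check that $H^i(X_C,\bL\otimes\bB_I)=V^i\otimes B_I$. The primitive comparison theorem \cite[Thm.~6.2.1]{DLLZ1} says that the groups $H^i(X_C,\bL/p)$ are finite, and that
$$R\Gamma(X_C,\bL/p)\otimes\cO_C/p\lra R\Gamma(X_C,\bL\otimes\cO^+/p)$$
is an almost isomorphism. After tilting and twisting by Frobenius, the same holds with $\widehat\cO^{\flat+}/(p^\flat)^a$ in place of $\cO^+/p$. By the freeness noted in \S\ref{sec:rings}, the comparison map for the rings $A_I$ is an almost isomorphism modulo $[p^\flat]^a$. It is then an almost isomorphism by completeness, and an isomorphism after inverting $[p^\flat]$. The same reduction, with \cite[Thm.~5.4.3]{DLLZ1}, shows that $\bB_I$ is an acyclic sheaf on large objects.

Evaluation at the test objects $T_I(S)$ gives a map from $\cH$ to the derived direct image of $\bB_I(\cE\otimes\cL)$ on $X_\et$. Over $X_\Kbar$ the element $[\pi^\flat]$ is a lift of $\pi$, so that $\bB_I(\cL)=\bB_I[\ell]$. Using $c_I$ we obtain maps
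$$H^i(X_\Kbar,\cH)\lra V^i\otimes t^{-h}B_I[\ell].$$
They are compatible with restriction in $I$, and with $G_K$, $\varphi$ and $N$. A given class comes from some $\cL_m$, so the degree in $\ell$ of its images is bounded. The limit over $I$ is $\alpha$.

For the last assertion, evaluate at $T_{\dR,n}(S)$, send $\ell_\pi$ to $0$, and pass to the limit over $n$. This evaluation factors through $U$, and it also factors through $T_I(S)$. On $T_I(S)$ it sends $\ell=\ell_{[\pi^\flat]}$ to $\log([\pi^\flat]/\pi)$. The two factorizations give the two maps to be compared.
\end{proof}

\subsubsection{Locally semistable sheaves}

\begin{lemma}\label{lem:unique}
Let $U$ be semistable. Two $F$-isocrystals on $\fU$ associated with the same local system are isomorphic, by a unique isomorphism compatible with the associations.
\end{lemma}

\begin{proof}
Let $\cF$ be their internal Hom, and let $\cF_\dR$ be the connection it defines on $U$. The associations give a $\varphi$-invariant compatible family $s$ of sections of $t^{-h'}\bB_I(\cF)$ over $U$, for some $h'$. It suffices to show that $s$ comes from a unique element of $H^0(\fU^\natural,\cF)$. That element is then $\varphi$-invariant, and the same argument produces its inverse.

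Let $\fU$ be semistable over $\cO_L$, and put $D=H^0(\fU^\natural,\cF\otimes\cL)$. Proposition \ref{prop:annulus}(3) gives $D\otimes_{L_0}L=H^0_\dR(U,\cF_\dR)$. By \eqref{eq:dR}, the family $s$ defines an element $s_\dR$ of this space.

Choose a point $z\in U$ outside the boundary whose residue field $L'$ is unramified over $L$. Define $D_z$ like $D$, using the pullback of $\cF$ to $\Spf\cO_{L'}$. A horizontal section is determined by its value at $z$. So we have an injection
$$D\otimes_{L_0}L\hookrightarrow(\cF_\dR)_z=D_z\otimes_{L_0'}L'=D_z\otimes_{L_0}L.$$
It is induced by the $L_0$-linear map $D\to D_z$, whence $(D\otimes_{L_0}L)\cap D_z=D$.

The tube of $\Spf\cO_{L'}$ is a disc. By Lemma \ref{lem:dwork}, a basis of $D_z$ is a basis of $\cF\otimes\cL$ on this disc. Hence the value of $s$ at $z$ lies in $(D_z\otimes B[1/t][\ell])^{G_{L'}}$, which is $D_z$ by \eqref{eq:berger}. This value is killed by $N$. It follows that $s_\dR=\iota(s')$ for a unique $s'\in D$, and that $Ns'=0$. So $s'\in H^0(\fU^\natural,\cF)$.

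Finally, $s$ and the image of $s'$ agree over $\bB_\dR$. They are equal because $\bB_I\to\bB_\dR^+$ is injective for $1\in I$. Indeed, by uniformity this can be checked over perfectoid fields, where $B_I$ is a principal ideal domain and $B_\dR^+$ is one of its completions.
\end{proof}

Consequently a locally semistable $\bL$ is associated with a canonical $F$-isocrystal on $X_\et$. It is defined on the semistable affinoids mapping to a member of the given covering.

\subsubsection{The comparison isomorphism in the proper case}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Every class in $H^i(X_\Kbar,\cH)$ is fixed by some $G_L$. By \eqref{eq:berger}, the map $\alpha$ takes values in $D_\pst(V^i)$. Consider
$$H^i(X_\Kbar,\cH)\otimes_{\Kur}\Kbar\xrightarrow{\ \alpha\ }D_\pst(V^i)\otimes_{\Kur}\Kbar\lra D_\dR(V^i)\otimes_K\Kbar.$$
The second map is injective. The composite is bijective by Propositions \ref{prop:HK} and \ref{prop:period} and by \eqref{eq:CdR}. So $\alpha$ is an isomorphism onto $D_\pst(V^i)$, and the filtrations correspond. Taking $G_K$-invariants gives the statement for $D_\st$.
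\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Part a) follows from Theorems \ref{thm:B} and \ref{thm:purity}. The criterion in b) holds because $\dim_KH^i_\dR(X,E)=\dim V^i$.

Suppose that $\fX$ is log smooth with reduced special fibre. Proposition \ref{prop:logsmooth} identifies $H^i_\HK(\fX_k,\cE)$ with log crystalline cohomology. The morphism $\fX\to\Spf\cO_K$ is saturated \cite[Thm.~II.4.2]{Ts}. So for every $L$ the base change $\fX_{\cO_L}$ is fine and saturated, and log smooth with reduced special fibre. Its log crystalline cohomology is that of $\fX_k$ tensored with $L_0$. By a), the dimension of $D_{\st,L}(V^i)$ does not depend on $L$. For large $L$ it equals $\dim V^i$, by Proposition \ref{prop:HK} and Theorem \ref{thm:B}. Hence $V^i$ is semistable.
\end{proof}

\begin{corollary}\label{cor:tame}
In the situation of Theorem \ref{thm:A}, the invariants of wild inertia in $D_\pst(V^i)$ are the colimit of the groups $H^i_\HK(\fX_{\cO_L,k},\cE)$ over the tame extensions $L/K$. Here $\fX_{\cO_L}$ is the saturated base change. These invariants depend only on the reduced log special fibre, the section $\pi$ and $\cE$.
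\end{corollary}

\begin{proof}
For tame $L$ the map $\fX_{\cO_L}\to\fX$ is Kummer \'etale. So $\fX_{\cO_L}$ is log regular, and its reduced special fibre is obtained from that of $\fX$ by base change. Apply Theorem \ref{thm:A} to it.
\end{proof}

\begin{remark}\label{rmk:sharp}
The following examples have constant coefficients.

(1) If $L/K$ is ramified, then $\fX=\Spf\cO_L$ is log regular and $V^0$ is not semistable.

(2) The extensions defined by $x^p-\pi$ and by $x^p+\pi x-\pi$ have the same reduced log special fibre, with $\pi\mapsto x^p$. Their discriminants differ, so the two modules $D_\pst(V^0)$ are not isomorphic. The special fibre therefore cannot determine the wild part.

(3) Let $p\ge5$. The plane cubics $y^2=x^3+\pi$ and $y^2=x^3+\pi^6$ are normal models. With the log structure of the base they have the same special fibre. But $D_\st(V^1)$ has dimension $0$ for the first and $2$ for the second. So log regularity cannot be replaced by normality.
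\end{remark}

\section{The local theory}

This chapter uses nothing from chapter 2 except the definitions and Lemma \ref{lem:hensel}, until Proposition \ref{prop:HK} enters in \S\ref{sec:purityproof}.

\subsection{Notations. First properties}

\begin{lemma}\label{lem:small}
(1) The small affines form a basis of the \'etale site of a log regular model.

(2) Let $\fU=\Spf R$ be small, with generic fibre $U$. Then $R=\cO^+(U)$, and $M^+(U):=M(U)\cap R$ is equal to $R^\times P$. In particular $\fU$ is functorial in $U$.

(3) In the situation of (2), let $Q\to M(U)$ be any chart of $U$, and let $Q'$ be the face of elements which become units. Then $M(U)=\cO(U)^\times\oplus_{Q'}Q$.

(4) The semistable affinoids form a basis of $X_\et$.
\end{lemma}

\begin{proof}
(1) Let $x$ be a closed point of the special fibre. After \'etale localization we have a chart $Q\to R$ inducing $Q\cong M_x/\cO_x^\times$, and $p=uf$ with $u$ a unit and $f\in Q$. The quotient of $R$ by $Q\setminus\{1\}$ is smooth over $k$ at $x$, say of dimension $r$. Choose $r$ units of $R$ inducing \'etale coordinates on it, and put $P=Q\times\Z^r$.

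The map $k[P]\to R/p$ is unramified at $x$. So near $x$ the ring $R/p$ is a quotient of an \'etale $k[P]$-algebra. Lifting this algebra and $u$ gives a surjection $\wR/(p-uf)\to R$. At $x$ both rings are log regular of dimension ${\rm rk}\,P^\gp$, hence integral \cite[Thm.~4.1]{K2}. So the surjection is an isomorphism near $x$. The strata defined by the faces not containing $f$ are normal and pass through $x$. Remove their components which do not contain $x$.

(2) The ring $R$ is normal, so $R=\cO^+(U)$. The stratum of any face of $P$ is normal and $p$-adically complete. Its special fibre is connected because $\fU$ is small. So all strata are irreducible, and all contain a point $x$ of the smallest one. The divisor of an element $m\in M^+(U)$ is supported on the strata of codimension one. At $x$, the element $m$ is a unit times some $q\in P$ \cite[Thm.~11.6]{K2}. Then $m$ and $q$ have the same divisor, so $m/q\in R^\times$.

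(3) All components of the boundary of $U$ contain a point $\xi$ of the stratum of the smallest face containing $f$. Hence $M(U)/\cO(U)^\times$ injects into $M_\xi/\cO_\xi^\times$. This monoid is the quotient of $Q$ by the elements invertible at $\xi$. By the injectivity, those elements form $Q'$. The claim follows.

(4) \'Etale locally, $X$ is the product of a smooth affinoid and a polydisc, with the coordinate hyperplanes as boundary \cite[Ex.~2.3.17]{DLLZ1}. By Hartl's theorem \cite{Ha}, a smooth affinoid has an \'etale covering by a space with a strictly semistable model over some $\cO_L$. Take the product with the formal affine space and shrink as in (1). Finally replace $L$ by its algebraic closure in $R[1/p]$, which is unramified over $L$. The same argument applies to every object of $X_\et$.
\end{proof}

Fix a framed $\fU$. Its \emph{tube} is the open subspace
$$\cT=\{|f|<1\}$$
of the generic fibre of $\Spf\wR$, with log de Rham algebra $\cO\otimes\bigwedge^\bullet P^\gp$. It is the union of the affinoids $\cT_\rho=\{|f|\le\rho\}$. These are test objects with chart $P$. The map $\wR\to\overline{\cO(\cT_\rho)}$ kills $p$ and $f$, so they map to $\fU^\natural$. We also write $\cT$ for the presheaf $\colim_\rho\cT_\rho$.

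Let $\varphi$ be the Frobenius lift of $\wR$ which is the $p$-th power on $P$. An $F$-isocrystal gives a \emph{$(\varphi,\nabla)$-module} on $\cT$, that is, a vector bundle $\cF$ with an integrable log connection and a horizontal isomorphism $\varphi^*\cF\cong\cF$.

\begin{proposition}\label{prop:tube}
The map $\cT\to\fU^\natural$ is a torsor under $T\mapsto\Hom(P^\gp,1+A_T^{\circ\circ})$. For every isocrystal $\cF$, evaluation gives $R\Gamma(\fU^\natural,\cF)\cong R\Gamma_\dR(\cT,\cF)$.
\end{proposition}

\begin{proof}
Let $x\in\fU^\natural(T)$. Lifts of $x$ to $\cT$ correspond bijectively to lifts of $P\to\Gamma(M_{\overline T})$ to $\Gamma(M_T)$. Indeed, such a lift gives a map $\WW[P]\to A_T^\circ$. By henselianity, $\wR\to\overline{A_T}$ then lifts uniquely to a $\WW[P]$-linear map to $A_T^\circ$. The image of $f$ is topologically nilpotent, so this map extends to some $\cO(\cT_\rho)$. The map on forms is dictated by $\dlog$, and it commutes with $d$ by continuity. Since $P^\gp$ is free, Lemma \ref{lem:hensel} shows that such lifts exist and form a torsor as stated.

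Thus $T\times_{\fU^\natural}\cT\cong\colim_{\rho<1}T\times\Delta_\rho^r$. Here $r$ is the rank of $P^\gp$, and $T\times\Delta_\rho^r$ is obtained from $T$ by the completed tensor product with the de Rham algebra of the closed polydisc of radius $\rho$. Termwise integration converges on every smaller polydisc. Hence
$$\DR(\cF)(T)\cong R\lim_\rho\DR(\cF)(T\times\Delta^r_\rho).$$
Take the limit over all $(T,x)$. The right side becomes $R\lim_\rho\DR(\cF)(\cT_\rho)=R\Gamma_\dR(\cT,\cF)$.
\end{proof}

\subsection{The de Rham cohomology of the tube}

In this section we regard rigid spaces as Berkovich spaces. This does not change the cohomology of coherent sheaves. Let $\Delta$ be the open unit disc.

Suppose that $P=\N^s\times\Z^c$, and let $y$ be a generator of $\N^s$ dividing $f$. Put $\cV=\{y=0\}$. By \'etaleness, the $y$-adic completion of $\wR$ is $(\wR/y)[\![y]\!]$, compatibly with $\varphi$ and the log derivations. So $\{|y|<1\}=\cV\times\Delta$. The next lemma is Dwork's trick.

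\begin{lemma}\label{lem:dwork}
Let $\cF$ be a $(\varphi,\nabla)$-module and $\cF_0=\cF|_\cV$. There is a $\varphi$-equivariant isomorphism $\cF_0\otimes\cO_{\cV\times\Delta}\cong\cF|_{\cV\times\Delta}$ under which $\nabla_{y\partial_y}=y\partial_y+\Theta$, with $\Theta$ a nilpotent linear endomorphism of $\cF_0$.
\end{lemma}

\begin{proof}
Frobenius acts on $\Hom(\cF_0\otimes\cO,\cF)$ by $\Phi(s)=\varphi_\cF\circ\varphi^*s\circ\varphi_{\cF_0}^{-1}$. Over $\cV\times\Delta_\rho$ this operator has some finite norm $c_\rho$, and $\Phi(y\delta)=y^p\Phi(\delta)$. Choose $s_0$ which is the identity modulo $y$, and write $\Phi(s_0)-s_0=y\delta$. Then $\Phi^{n+1}s_0-\Phi^ns_0$ has norm at most $\rho^{p^n}c_\rho^n\|\delta\|$. So $\Phi^ns_0$ converges to a $\Phi$-invariant $s$.

The map $s$ is invertible on $\cV\times\Delta_\epsilon$ for some $\epsilon>0$. By invariance it is invertible on the inverse images of this set under the powers of $\varphi$, and these exhaust $\cV\times\Delta$.

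In this trivialization write $\nabla_{y\partial_y}=y\partial_y+\Theta(y)$. Horizontality of Frobenius gives $\Theta(y)=p\,\Phi(\Theta(y))$. So $\Theta(y)$ is a power series in $y^{p^n}$ for every $n$, hence constant. The coefficients $c_j$, $j\ge1$, of its characteristic polynomial satisfy $c_j=p^j\varphi(c_j)$. They vanish, since $\varphi$ does not increase the supremum norm.
\end{proof}

We return to an arbitrary frame.

\begin{proposition}\label{prop:annulus}
Let $\cF$ be a $(\varphi,\nabla)$-module on $\cT$.

(1) For $0<r<r'<1$, restriction gives $R\Gamma_\dR(\cT,\cF)\cong R\Gamma_\dR(\{r<|f|<r'\},\cF)$.

(2) If $f$ is a power of $Z\in P$, then $R\Gamma_\dR(\cT,Z\cF)=0$.

(3) If $\fU$ is semistable over $\cO_L$ and $\cE$ is an $F$-isocrystal on $\fU$, then $\iota$ induces $R\Gamma_\dR(\cT,\cE\otimes\cL)\otimes_{L_0}L\cong R\Gamma_\dR(U,E)$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a free monoid.} Choose a regular projective subdivision of the cone dual to $P$, and pull the corresponding toric resolution back to $\wR$. Frobenius lifts to it. The log differentials are pulled back, and the derived direct image of $\cO$ is $\cO$. So the de Rham cohomology of $\cF$, or of $Z\cF$, over any open subset of $\cT$ is unchanged. By Mayer--Vietoris for the affine toric charts, we may assume that $P=\N^s\times\Z^c$. Then $f$ is a unit times $y_1^{n_1}\cdots y_a^{n_a}$ with all $n_j>0$. In (3) this is already the case.

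Consider $\tau=(|y_1|,\dots,|y_a|)\colon\cT\to[0,1]^a\setminus\{(1,\dots,1)\}$. For $O$ open in the target put $H(O)=R\Gamma_\dR(\tau^{-1}O,\cF)$. For $J\subset\{1,\dots,a\}$ put
$$O_J=\{x: x_j<1\text{ for all }j\in J\},\qquad w_J(x)=\prod_{j\in J}x_j^{n_j}.$$
The sets $O_{\{i\}}$ cover the target, and their intersections are the $O_J$ with $J\neq\emptyset$. So it suffices to prove each assertion over such an $O_J$.

\smallskip
\emph{Step 2: one variable.} Fix $i$, put $y=y_i$, and use Lemma \ref{lem:dwork}. The map $g\colon\cV\times\Delta\to|\cV|\times[0,1)$, given by the projection and $|y|$, is proper. Every point of its target has a basis of compact neighbourhoods with affinoid inverse images. So coherent sheaves are $g_*$-acyclic. The germs of $g_*\cF$ are Laurent series $\sum e_jy^j$ with coefficients in $\cF_0$; where $|y|=0$ they are power series.

The operator $\nabla_{y\partial_y}$ acts on $e_j$ by $j+\Theta$. For $j\ne0$ this has an inverse whose norm grows at most polynomially in $j$. So $\nabla_{y\partial_y}$ is bijective on the germs without constant term, and the constant terms form its generalized kernel. The de Rham complex is the Koszul complex of commuting operators, one of which is $\nabla_{y\partial_y}$. Therefore the constant terms form a subcomplex which is quasi-isomorphic to $g_*\DR(\cF)$. This subcomplex is the inverse image of a complex $\cK=\cF_0\otimes\bigwedge^\bullet P^\gp$ on $|\cV|$.

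The germs of $g_*Z\cF$ lie in $y\,g_*\cF$. At $|y|=0$ they have no constant term, and over $\tau^{-1}O_J$ with $i\in J$ the sections of $Z\cF$ are power series in $y$ without constant term. So $\nabla_{y\partial_y}$ is bijective on the direct image of $Z\cF$ on $|\cV|$. This proves (2).

Let $O\subset O_{\{i\}}$ be open, and suppose that each line parallel to the $i$-th axis meets it in an interval or not at all. The corresponding open subset of $|\cV|\times[0,1)$ has an open image $\cV_O\subset\cV$. Locally on $\cV_O$ it has a constant section, onto which it contracts linearly along the fibres. By homotopy invariance of sheaf cohomology \cite[\S2.7]{KS},
\begin{equation}\label{eq:interval}
H(O)=R\Gamma(\cV_O,\cK).
\end{equation}

\smallskip
\emph{Step 3: proof of (1).} We claim that for $J\ne\emptyset$, any $J'$ and $0<r<1$,
\begin{equation}\label{eq:claim}
H(O_J)\cong H\bigl(O_J\cap\{w_{J'}>r\}\bigr).
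\end{equation}
Use induction on $|J'|$, the case $J'=\emptyset$ being trivial. If $i\in J\cap J'$, then \eqref{eq:interval} allows us to replace $J'$ by $J'\setminus\{i\}$. If $J\cap J'=\emptyset$, cover $O_J$ by $O_J\cap\{w_{J'}>r\}$ and the sets $O_{J\cup\{j\}}$ for $j\in J'$. On each finite intersection of these, restriction to $\{w_{J'}>r\}$ is an isomorphism. This is trivial if the first set occurs, and follows from the preceding case otherwise. Mayer--Vietoris proves the claim.

Now take $i\in J$, let $J'$ be the complement of $\{i\}$, and put $w=w_{\{1,\dots,a\}}$. The sets $O_J\cap\{r<w<r'\}$ and $O_J\cap\{w_{J'}>r\}$ meet the same lines parallel to the $i$-th axis, in intervals. So \eqref{eq:interval} and \eqref{eq:claim} give (1).

\smallskip
\emph{Step 4: proof of (3).} Extend scalars from $L_0$ to $L$, which does not affect the preceding steps. Then $U$ is the subspace $Z=\pi_L$ of $\cT$, where $Z=y_1\cdots y_a$. Write $\pi=v\pi_L^e$ with $v\in\cO_L^\times$, and use the lift $\tilde\pi=[\bar v]Z^e$ and the generator $\ell=\ell_{\tilde\pi}$. We have $\varphi\ell=p\ell$ and $\nabla\ell=e\dlog Z$. On $U$ the map $\iota$ sends $\ell$ to a constant $c\in L$.

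Take $i\in J$, and let $\cV'\subset\cV$ be defined by $|y_j|<1$ for $j\in J\setminus\{i\}$ and by $\prod_{j\ne i}|y_j|>|\pi_L|$. By \eqref{eq:claim} we may replace $\tau^{-1}O_J$ by $\cV'\times\Delta$. The part of $U$ over $O_J$ is the graph of $y_i=\pi_L/\prod_{j\ne i}y_j$ over $\cV'$. By \eqref{eq:interval}, we must compare two complexes on $\cV'$: the complex $\cK$ of $\cE\otimes\cL_m$, and the de Rham complex of the graph.

Filter both by the degree of the forms in the variables other than $y_i$. On the graded pieces we find copies of the map
$$\Bigl[\cE_0[\ell]_{\le m}\xrightarrow{\ \Theta+e\,d/d\ell\ }\cE_0[\ell]_{\le m}\Bigr]\lra\cE_0,\qquad\ell\mapsto c.$$
Let $n$ be such that $\Theta^n=0$. For $m\ge n$ the kernel of $\Theta+e\,d/d\ell$ is $\exp(-\ell\Theta/e)\cE_0$, which maps isomorphically to $\cE_0$. The cokernel at level $m$ maps to zero at level $m+n$. So we get an isomorphism on cohomology in the colimit over $m$.
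\end{proof}

\subsection{The log smooth case}

Let $\WW^+$ denote $\WW$ with the log structure $\N\to\WW$ sending a generator $Z$ to $0$. It lifts the log point $k$, with $Z$ lifting $\pi$.

\begin{proposition}\label{prop:logsmooth}
Let $\fX$ be log smooth over $\cO_K$ with reduced special fibre. Then $H^i_\HK(\fX_k,\cE)\cong H^i\bigl((\fX_k/\WW^+)_{\rm cris},\cE\bigr)$, compatibly with $\varphi$ and $N$.
\end{proposition}

\begin{proof}
\'Etale locally, $\fX$ is \'etale over $\cO_K\langle P\rangle/(Z-\pi)$ for a log smooth chart $Z\in P$ with $P^\gp$ free \cite[Thm.~3.5]{K1}. This gives a frame in which $f$ is a power of $Z$. The ring $\wR/(Z)$ is a log smooth lift of $\fU_k$ over $\WW^+$, and it is reduced.

Choose an \'etale hypercovering by such affines, with embeddings into log smooth $\WW[Z]$-schemes, as in \cite{HK}. Form the completed divided power envelopes over $\WW^+$ and invert $p$. With their de Rham algebras relative to $\WW^+$ they form a simplicial test object. Its de Rham complex with values in $\cE$ computes the log crystalline cohomology, which we denote by $R\Gamma_{\rm cris}$. On this test object $Z$ is a horizontal lift of $\pi$. Evaluation, with $\ell_Z\mapsto0$, gives the comparison map, and it commutes with $\varphi$.

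The map factors through the de Rham complex of $\cE[\ell]$ formed with absolute differentials. By the definition of the monodromy operator $N_{\rm cris}$ \cite[\S3]{HK}, that complex is the fibre of $N_{\rm cris}+d/d\ell$ on $R\Gamma_{\rm cris}[\ell]$. So $N=-d/d\ell$ corresponds to $N_{\rm cris}$.

It remains to prove that the map is an isomorphism on each affine. By the crystalline Poincar\'e lemma we may use the lift $\wR/(Z)$. By Propositions \ref{prop:tube} and \ref{prop:annulus}(2), the source is the absolute de Rham complex of $(\cE/Z\cE)[\ell]$. The target is the relative de Rham complex of $\cE/Z\cE$.

Since $\wR/(Z)$ is reduced, it has a finite filtration by monomial ideals whose graded pieces are indexed by the faces $G\not\ni Z$. The piece for $G$ is generated by the interior monomials of $G$, and it is an ideal of $\wR/(P\setminus G)$. Choose $\lambda\colon P^\gp\to\Q$ vanishing on $G$ with $\lambda(Z)=1$. The corresponding operator $\nabla_\lambda$ is linear on $\cE/(P\setminus G)\cE$. It is nilpotent there, by the last argument in the proof of Lemma \ref{lem:dwork}.

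Let $C_G$ be the relative de Rham complex of the graded piece. The absolute complex with $\ell$ adjoined is the fibre of $\nabla_\lambda+d/d\ell$ on $C_G[\ell]$. This operator is surjective. Its kernel is $\exp(-\ell\nabla_\lambda)C_G$, which $\ell\mapsto0$ maps isomorphically to $C_G$.
\end{proof}

\subsection{The perfectoid tower}

From now on $\fX=\Spf R$ is small, with frame $(P,f,\wR,u)$ and tube $\cT$. For $n\ge0$ put
$$\wR_n=\wR\otimes_{\Z[P]}\Z[P^{1/p^n}],\qquad R_n=\wR_n/(p-uf).$$
This is a frame of $\fX_n=\Spf R_n$. Let $X_n$ be the generic fibre and $\cT_n$ the tube of $\fX_n$. Define
$$Y_n=\bigl\{|p|^p\le|f|\le|p|^{1/p}\bigr\}\subset\cT_n,\qquad Y_n^\circ=\bigl\{|p|^p<|f|<|p|^{1/p}\bigr\}.$$
Then $X_n$ is the closed subspace $p=uf$ of $Y_n$, and it lies in $Y_n^\circ$.

\begin{lemma}\label{lem:kummer}
Let $\cF$ be an $F$-isocrystal on $\fX$.

(1) The map $R\Gamma_\dR(\cT,\cF)\to R\Gamma_\dR(Y_n^\circ,\cF)$ is an isomorphism.

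(2) The map $R\Gamma_\dR(X,\cF)\to R\Gamma_\dR(X_n,\cF)$ is split injective.
\end{lemma}

\begin{proof}
The de Rham complexes of $\cT_n$ and $X_n$ are graded by the finite group $(P^\gp)^{1/p^n}/P^\gp$. As $P$ is saturated, their parts of degree zero are the complexes of $\cT$ and $X$. This proves (2).

Over $K'=K_0(\mu_{p^n})$ the grading is an action of the dual group $\Gamma$, which multiplies monomials by $p$-power roots of unity. These roots of unity lie in $1+K'^{\circ\circ}$. So for $\gamma\in\Gamma$ the two maps ${\rm pr}$ and ${\rm pr}\circ\gamma$ from $\cT_{n,K'}$ to $\cT_n$ induce the same map to $\fX_n^\natural$. By Proposition \ref{prop:tube} they induce the same map on cohomology. Thus $\Gamma$ acts trivially, and $R\Gamma_\dR(\cT,\cF)=R\Gamma_\dR(\cT_n,\cF)$. Now apply Proposition \ref{prop:annulus}(1) to $\cT_n$.
\end{proof}

\subsubsection{Tilting}

Since $\wR/p$ is \'etale over $k[P]$, the colimit of the rings $\wR_n/p$ is the perfection of $\wR/p$. Let $R^\flat$ be its $f$-adic completion. The $(p,f)$-adic completion of $\colim\wR_n$ is $W(R^\flat)$, and the elements of $P$ become Teichm\"uller representatives. The element $p-u[f]$ is primitive of degree one. Hence
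$$R_\infty:=(\colim R_n)^\wedge=W(R^\flat)/(p-u[f])$$
is perfectoid, with tilt $R^\flat$. Put $X_\infty=\Spa R_\infty[1/p]$.

Take $\varpi=f$ and $I=[1/p,p]$, and put $Y=\Spa B_I(R^\flat[1/f])$. A continuous map from $B_I(R^\flat[1/f])$ to a uniform Banach algebra is the same as a compatible system of maps from the $\wR_n$ satisfying the inequalities that define $Y_n$. Thus $\cO(Y)$ is the completion of $\colim\cO(Y_n)$ for the spectral norm. The transition maps are isometric, because $Y_{n+1}\to Y_n$ is finite and surjective. The same holds for $X_\infty$ and the $X_n$. The closed immersions $X_n\to Y_n$ give in the limit the map $\theta\colon X_\infty\to Y$.

Call an affinoid $W\to X$ \emph{standard} if it is a composite of rational embeddings and finite \'etale maps. Standard affinoids form a basis of $X_\et$ which is stable under fibre products. For standard $W$, put $W_n=W\times_XX_n$. The limit $W_\infty$ is an affinoid perfectoid space which is standard over $X_\infty$. Put
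$$Y_W=\Spa B_I\bigl(\cO(W_\infty)^\flat\bigr).$$
The space $Y_W$ is standard over $Y$. The functor $W\mapsto Y_W$ preserves fibre products and coverings, and $Y_W\times_YX_\infty=W_\infty$. These facts follow from the tilting equivalence and from the formula $Y_S^\diamond=S\times{\rm Spd}\,\Q_p$; see \cite[\S\S3.6, 5.3]{KL} and \cite[\S II.1]{FS}.

Rational subsets and finite \'etale covers descend to a finite level of a tower, and so do morphisms between them and coverings; see \cite[\S2.6]{KL} and \cite[Prop.~11.23]{Sc}. So for large $n$ we obtain standard affinoids
$$Y_{W,n}\lra Y_n\quad\text{with}\quad Y_{W,n}\times_{Y_n}Y=Y_W,\qquad Y_{W,n}\times_{Y_n}X_n=W_n .$$
The pro-object $(Y_{W,n})_n$ and the closed immersions $W_n\to Y_{W,n}$ are functorial in $W$. The ring $\cO(Y_W)$ is the completion of $\colim\cO(Y_{W,n})$ for the spectral norm. Indeed it is uniform, and the density of the colimit is preserved by rational localization and by finite \'etale base change. The same holds for $\cO(W_\infty)$ and the $\cO(W_n)$.

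\subsubsection{Reductions}

Let $A$ be a Banach ring with a multiplicative map $P\to A^\circ$. Let $P'$ be the face of elements which become units in $A$. Let $M^+(A)$ be the submonoid of $A^\times\oplus_{P'}P$ consisting of the elements that map to $A^\circ$. Define the prelog ring
$$\red(A)=\bigl(M^+(A)/(1+A^{\circ\circ})\lra\overline A\bigr).$$
We regard $Y_{W,n}$ and $W_n$ as test objects, with the log structures given by $M^+$ and their log de Rham algebras. We need three properties of this construction.

\smallskip
(R1) If $A$ is the completion of an isometric union of uniform Banach rings $A_n$, then $\red(A)=\colim\red(A_n)$. Indeed $A^{\circ\circ}$ is open, and an element of $A_n$ which is invertible in $A$ is invertible in some $A_m$.

\smallskip
(R2) If $A$ is perfectoid and $P\to A^\circ$ comes from a map $P\to A^{\flat\circ}$, then $\sharp$ induces $\red(A^\flat)\cong\red(A)$. Only the surjectivity on units needs comment. By the approximation lemma \cite[Cor.~3.6.7]{KL}, for $a\in A$ and $\epsilon>0$ there is $b\in A^\flat$ with $|a-b^\sharp|\le|p|\max(|b^\sharp|,\epsilon)$ at all points of rank one. If $a$ is a unit and $\epsilon$ is small, then $b^\sharp\in a(1+A^{\circ\circ})$.

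\smallskip
(R3) The Teichm\"uller map induces $\red(A^\flat)\to\red(B_I(A^\flat))$, because it is additive modulo $p$. Its composite with $\theta$ is $\sharp$.

\begin{lemma}\label{lem:key}
Let $U\in X_\et$ be small, let $W$ be standard, and let $W\to U$ be an $X$-morphism. For large $n$ there is a morphism
$$\beta\colon Y_{W,n}\lra\fU^\natural,$$
natural in the pair $W\to U$ as a morphism of pro-objects, with two properties.

(1) Its composite with $\fU^\natural\to\fX^\natural$ is $Y_{W,n}\to\cT\to\fX^\natural$.

(2) Its restriction to $W_n$ is $W_n\to U\to\fU^\natural$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:small}(2) and (3), the prelog ring $\red(\cO(U))$ is a chart of the reduced special fibre of $\fU$. Using (R2), (R3) and (R1) in turn, form the composite
$$\red\cO(U)\to\red\cO(W_\infty)\cong\red\cO(W_\infty)^\flat\to\red\cO(Y_W)=\colim_n\red\cO(Y_{W,n}).$$
The ring of $\red\cO(U)$ is of finite type over $k$. Its monoid is obtained from the units by adjoining a fine monoid. So the composite factors through some level $n$, and any two factorizations agree at a higher level. This defines $\beta$ and proves its naturality.

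For (1), the composite is the identity on $P$. An element $a\in\wR\subset W(R^\flat)$, with reduction $\bar a\in R^\flat$, satisfies $a\equiv[\bar a]$ and $\theta(a)\equiv\bar a^\sharp$ modulo $p$. So the class of $\theta(a)\in R$ is sent to the class of $a$, as required.

Property (2) holds over $W_\infty$ by (R3). By (R1) it holds over $W_n$ for large $n$.
\end{proof}

\subsection{Proof of the purity theorem}\label{sec:purityproof}

\begin{proof}[Proof of Theorem \ref{thm:purity}]
The functor $\fU\mapsto R\Gamma(U_\et,\cH)$ is a sheaf on $\fX_\et$. So it suffices to show, for small $\fX$, that
$$c\colon R\Gamma(\fX^\natural,\cE\otimes\cL)\lra R\Gamma(X_\et,\cH)$$
is an isomorphism. For standard $W$ put
$$\cG(W)=\colim_nR\Gamma_\dR(Y_{W,n},\cE\otimes\cL),\qquad\cG'(W)=\colim_nR\Gamma_\dR(W_n,E).$$
In the first formula the coefficients are pulled back from $\cT$. A finite covering of $W$ induces coverings of $Y_{W,n}$ and $W_n$ for large $n$, compatibly with fibre products. By \'etale descent for vector bundles, $\cG$ and $\cG'$ are sheaves on $X_\et$, and their derived global sections are $\cG(X)$ and $\cG'(X)$. Restriction to $W_n$, with $\ell_\pi\mapsto0$, gives a map $\cG\to\cG'$.

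By Lemma \ref{lem:key}(1), evaluation along $\beta$ gives maps $R\Gamma(\fU^\natural,\cE\otimes\cL)\to\cG(W)$. They are natural in $W\to U$, so they define a map of sheaves $\cH\to\cG$. By Lemma \ref{lem:key}(2), the square
$$\begin{array}{ccc}
\cH&\lra&\cG\\
{\scriptstyle\iota}\big\downarrow&&\big\downarrow\\
\DR(E)&\lra&\cG'
\end{array}$$
commutes. Take cohomology over $X$ and restrict from $Y_n$ to $Y_n^\circ$, which contains $X_n$. We obtain maps
$$H^i(\fX^\natural,\cE\otimes\cL)\xrightarrow{\ c\ }H^i(X_\et,\cH)\xrightarrow{\ r\ }\colim_nH^i_\dR(Y_n^\circ,\cE\otimes\cL)\xrightarrow{\ q\ }\colim_nH^i_\dR(X_n,E).$$

By Lemma \ref{lem:key}(1) with $U=W=X$, the composite $r\circ c$ is pullback along $Y_n^\circ\to\cT\to\fX^\natural$. It is bijective by Proposition \ref{prop:tube} and Lemma \ref{lem:kummer}(1). Hence $r$ is surjective.

By the square, $q\circ r$ is $\iota$ followed by pullback from $X$ to $X_n$. The map $\iota$ is injective by Proposition \ref{prop:HK}, and the pullback is injective by Lemma \ref{lem:kummer}(2). Hence $r$ is injective.

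So $r$ is bijective, and therefore $c$ is bijective.
\end{proof}

\section{List of symbols}

\noindent $B_I$, $B$, $\ell$: period rings and the logarithm of $[\pi^\flat]$, \S2.1.1

\noindent $(P,f,\wR,u)$: a frame, \S2.1.2

\noindent $T$, $\overline T$, $\fX^\natural$: test objects, their reductions, the presheaf of a model, \S\S2.2.1--2.2.2

\noindent $\cL$, $H^i_\HK$: the logarithm isocrystal and Hyodo--Kato cohomology, \S2.2.3

\noindent $\cH$, $E$, $\iota$: the Hyodo--Kato sheaf, the connection on $X$, the Hyodo--Kato map, \S2.2.4

\noindent $T_I(S)$, $\bB_I(\cE)$, $T_{\dR,n}(S)$: period test objects and sheaves, \S\S2.3.1--2.3.2

\noindent $\cT$: the tube of a frame, \S3.1

\noindent $X_n$, $Y_n$, $Y_{W,n}$, $\red$: the towers and the reduction functor, \S3.4

\end{document}
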